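\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Op}{O_\prec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The second order $R$-transform and the eigenvalue law\\ of products of invariant matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that free probability up to second order determines, in total variation, the eigenvalues of a product of independent bi-unitarily invariant random matrices. Outside any circle drawn inside the limiting ring, the joint law of all the eigenvalues is asymptotically that of a two-dimensional Coulomb gas, multiplied by an explicit Gaussian likelihood ratio. The potential of the gas comes from the $S$-transform. The likelihood ratio comes from the infinitesimal distribution and the second-order $R$-transform.

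Among the applications is a four moment theorem in total variation for a Haar unitary matrix times a matrix with independent entries. In the Appendix we carry the comparison over to the maximum of the characteristic polynomial.
\end{abstract}

\section{Introduction}

Free probability computes the limiting spectra of sums and products of independent random matrices. For products, the basic tool is Voiculescu's $S$-transform \cite{V87}, and this transform also solves a non-normal problem. Call an $N\times N$ random matrix $X$ \emph{bi-invariant} if its law does not change when it is multiplied on either side by a unitary matrix. The eigenvalues of such a matrix fill a single ring \cite{GKZ11}, with a radial profile given by the $S$-transform of the limiting distribution of $A=X^*X$ \cite{HL00}.

Second-order freeness \cite{MS06,CMSS07} refines the theory to the fluctuations of traces. If $G_a(z)$ is the limiting Cauchy transform of $A$, and $G_a(z,w)$ is the limiting covariance of $\Tr(z-A)^{-1}$ and $\Tr(w-A)^{-1}$, then the second-order $R$-transform is determined by
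\begin{equation}\label{cmss}
G_a(z,w)=G_a'(z)G_a'(w)\,R_a\big(G_a(z),G_a(w)\big)+\frac{\partial^2}{\partial z\,\partial w}\log\frac{G_a(z)-G_a(w)}{z-w}.
\end{equation}
Arizmendi, Lionni and Sigarreta \cite{ALS26} recently expressed $R_{ab}(x,y)$, for second-order free $a$ and $b$, through the transforms of the two factors.

How much of the spectrum itself do these transforms see? At first sight they see little, since traces of powers of a non-normal matrix only reach analytic test functions. Benaych-Georges and Rochet \cite{BR16} proved a central limit theorem for such functions, in which only the two radii of the ring appear, and they left the other fluctuations open. The ring law is known down to the optimal scale \cite{BES19}, and Kieburg and K\"osters \cite{KK16} found an exact formula for the joint density of the eigenvalues. For Ginibre matrices, truncated unitary matrices and their products, this density is that of a Coulomb gas, about which far more is known; see for instance \cite{RV07}. For general singular values it is not.

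The main contribution of this paper is that the transforms nevertheless determine the asymptotic probability of \emph{every} event concerning the eigenvalues outside a circle inside the ring. We now make this precise.

Let $\mu$ be a compactly supported probability measure on $[0,\infty)$ which is not a point mass. A sequence of bi-invariant matrices is \emph{regular}, with limit $\mu$, if $\PP(\|A\|\le K)\to1$ for some $K$ and if
\[
\Psi_N(v)=\log\det(1+vA)-N\int\log(1+va)\,d\mu(a)
\]
converges in law, uniformly on a complex neighbourhood of each compact subset of $[0,\infty)$, to a Gaussian function $\Psi$, which may be deterministic. The mean of $\Psi$ encodes the infinitesimal distribution of $A$, and its covariance encodes the second-order distribution. For $0\le s<\mu((0,\infty))$ put $y(s)=-sS_\mu(-s)$, $v(s)=-y(s)/(1-s)$, and
\begin{equation}\label{data}
\begin{gathered}
\ell(s)=-\log S_\mu(-s),\qquad m(s)=\frac{d}{ds}\,\E\Psi(v(s)),\\
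H(s,s')=\dot y(s)\dot y(s')\,R_a\big(y(s),y(s')\big)+\frac{\partial^2}{\partial s\,\partial s'}\log\frac{y(s)-y(s')}{s-s'},
\end{gathered}
\end{equation}
where a dot denotes the derivative in $s$. For a product $X=X_1\cdots X_d$ of independent regular matrices, let $\ell$, $m$ and $H$ be the sums of these functions over the factors. They are defined on $[0,s_*)$, where $s_*=\min_i\mu_i((0,\infty))$. The function $\ell$ decreases from $\log r_+^2$ to $\log r_-^2$, where $r_\pm$ are the radii of the ring. Fix $r\in(r_-,r_+)$ and define $s_0$ by $\ell(s_0)=\log r^2$.

We compare the eigenvalues of $X$ with the Coulomb gas of density proportional to
\begin{equation}\label{gas}
\prod_{i<j}|z_i-z_j|^2\prod_{i=1}^N e^{-NV(\log|z_i|^2)+W(\log|z_i|^2)}.
\end{equation}
Here $V$ is any smooth convex function with $V'(-\infty)\le0$, and $W$ is any bounded smooth function, such that
\begin{equation}\label{VW}
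V'(x)=1-s\quad\text{and}\quad W(x)=\tfrac12\big(\log V''(x)-x\big)\qquad\text{at }x=\ell(s),
\end{equation}
for all $s$ in a neighbourhood of $[0,s_0]$. The Ginibre ensemble is the case $V(x)=e^x$, $W=0$. Let $P_N$ be the law of the set of eigenvalues of $X$ in $\{|z|>r\}$, and let $C_N$ be the law of the set of points of the gas in the same region.

Finally, let $\cT$ be the space of smooth real functions which vanish near $(-\infty,\log r^2]$ and are constant near $[\log r_+^2,\infty)$. For $f\in\cT$ put
\[
L_N(f)=\sum_{|z_i|>r}f(\log|z_i|^2)-N\int_0^{s_0}f(\ell(s))\,ds.
\]
Let $\Gamma$ be the law of the Gaussian field $(\cL(f))_{f\in\cT}$, linear in $f$, with
\[
\E\cL(f)=\int_0^{s_0}f'(\ell(s))\,m(s)\,ds,\qquad
\Var\cL(f)=\int_\R f'(x)^2dx+\iint_{[0,s_0]^2}f'(\ell(s))f'(\ell(s'))H(s,s')\,ds\,ds'.
\]
Let $\Gamma_0$ be the law obtained for $m=H=0$. We write $\|\cdot\|$ for the total variation norm of a signed measure.

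\begin{mthm}
Let $X$ be a product of $d\ge1$ independent regular bi-invariant matrices, and let $r_-<r<r_+$. The measures $\Gamma$ and $\Gamma_0$ are equivalent. If $D=d\Gamma/d\Gamma_0$, then for all $f_1,\dots,f_j\in\cT$ and every bounded continuous $\Phi:\R^j\to\R$,
\[
\lim_{N\to\infty}\Big\|P_N-\Phi\big(L_N(f_1),\dots,L_N(f_j)\big)\,C_N\Big\|
=\E_{\Gamma_0}\Big|D-\Phi\big(\cL(f_1),\dots,\cL(f_j)\big)\Big|.
\]
In particular, $P_N$ and $C_N$ are mutually contiguous, and $\|P_N-C_N\|\to\|\Gamma-\Gamma_0\|$.
\end{mthm}

The right-hand side can be made arbitrarily small. Thus two laws on configurations of order $N$ points differ only by a function of a few smooth radial statistics, and this function is explicit; see \eqref{D}. Nothing is assumed about the smallest singular values. Some part of the spectrum has to be left out: if the singular values are deterministic, then so is $\prod|z_i|$, and the law of the whole spectrum is singular with respect to \eqref{gas}. The theorem concerns complex matrices, and we make no claim for real ones.

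We draw several consequences. Two regular matrices with the same $\mu$ have asymptotically the same eigenvalue law in $\{|z|>r\}$ if and only if they have the same infinitesimal distribution and the same second-order $R$-transform (Corollary \ref{invariant}). Every limit law of the gas that is stable under radial changes of $W$ holds for $X$ (Corollary \ref{transfer}). The formula of \cite{ALS26} is equivalent to the additivity of $H$ (Proposition \ref{additive}). If $U$ is Haar unitary and $Y$ has independent entries with the Gaussian moments listed in Corollary \ref{four}, then the eigenvalues of $UY$ outside any small disc are at distance $o(1)$ from those of a Ginibre matrix.

The proof starts from known identities. The link between the eigenvalues of a bi-invariant matrix and the diagonal of its QR decomposition is contained in \cite{KK16,KK19}, and it extends a theorem of Kostlan \cite{K92}. Gorin and Sun \cite{GS22} related this diagonal to the $S$-transform, and a kernel of the form $H$ appears in their work on Lyapunov exponents. We approximate the joint law of the diagonal entries in total variation. For this we combine the method of characteristics, as used in \cite{HL19}, with Le Cam's theory of contiguity \cite[Chapter 6]{vdV98}. The closest result in spirit that we know is the comparison of perturbative Hermitian multi-matrix models by approximate transport \cite{FG16}.

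The paper is organized as follows. Sections \ref{s2} and \ref{s3} contain the preliminaries on pivots and on transforms. Section \ref{s4} gives the estimates needed for the Main Theorem, which is proved in Section \ref{s5}. Section \ref{s6} contains the applications, and the Appendix treats the characteristic polynomial.

\section{Bi-invariant matrices, pivots and Coulomb gases}\label{s2}

\subsection{The pivot vector}

For a matrix $X$, let $e^{\xi_k}$ be the squared distance from column $k+1$ to the span of the first $k$ columns. We call $\xi=(\xi_0,\dots,\xi_{N-1})$ the \emph{pivot vector} of $X$. If $X$ is invertible and $X=QR$ is its QR decomposition, then $e^{\xi_k}=|R_{k+1,k+1}|^2$.

Consider also a random configuration with a density
\begin{equation}\label{form}
|\Delta(z)|^2F(\log|z_1|^2,\dots,\log|z_N|^2),
\end{equation}
where $\Delta$ is the Vandermonde determinant and $F$ is symmetric. Its pivot vector is, by definition, the random vector with density proportional to $F(x_0,\dots,x_{N-1})\exp\sum_k(N-k)x_k$.

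\begin{prop}\label{kernel}
Consider either the eigenvalues of a bi-invariant matrix or a configuration of the form \eqref{form}, and let $\xi$ be the pivot vector.

\smallskip\noindent\textbf{a)} Given $\xi$, let $J=\{k:\xi_k>\log r^2\}$. Choose points $(z_k)_{k\in J}$ with $|z_k|^2=e^{\xi_k}$, whose arguments have density proportional to $|\det(z_k^{N-1-l})_{k,l\in J}|^2$. The resulting set has the law of the set of points in $\{|z|>r\}$.

\smallskip\noindent\textbf{b)} For each $x$, the probability $\PP(\xi_k>x)$ is non-increasing in $k$.

\smallskip\noindent\textbf{c)} The pivot vector of a product of independent bi-invariant matrices has the law of the sum of their pivot vectors.
\end{prop}

\begin{proof}
Start with \eqref{form}. Expand $\Delta$ along the rows of the points of modulus greater than $r$, and integrate over the other points. Terms with different sets of exponents are orthogonal. So, up to a normalizing constant, the outer points have density
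\[
\sum_J\big|\det(z_i^{N-1-l})_{i,\,l\in J}\big|^2F_J,\qquad
F_J=\int F\prod_{l\notin J}e^{(N-l)x_l}\mathbf 1_{\{x_l\le\log r^2\}}\,dx_l .
\]
The function $F_J$ is symmetric in the outer moduli. Averaging the term $J$ over the arguments replaces the squared determinant by the permanent of $(|z_i|^{2(N-1-l)})$. The result is the law of the unordered values $(\xi_k)_{k\in J}$ on the event that $J$ is the set of outer indices. This proves a). For b), note that if $k<l$ and $x_k<x_l$, then exchanging $x_k$ and $x_l$ increases the density of $\xi$.

Next let $X$ have a bi-invariant density $g$. By the Schur decomposition, its eigenvalues have density \eqref{form}, with $F$ proportional to $\int g(\operatorname{diag}(z)+T)\,dT$, the integral being over strictly upper triangular matrices. This function depends only on the moduli and is symmetric \cite[Section 2.1]{KK16}. The QR decomposition has Jacobian proportional to $\prod_iR_{ii}^{2(N-i)+1}$, so the two definitions of $\xi$ agree.

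For a general bi-invariant $X$, apply this to $X+\varepsilon G$, with $G$ an independent Ginibre matrix, and let $\varepsilon\to0$. The eigenvalues converge almost surely. So do the pivots, because the first $\operatorname{rank}X$ columns of $X$ are almost surely independent. This gives a) and b) for all but countably many $r$ and $x$, and the other values follow by limits from above.

For c), write $X_2=Q_2R_2$. The matrix $X_1Q_2$ is independent of $X_2$ and has the law of $X_1$. If $X_1Q_2=Q_1R_1$, then $X_1X_2=Q_1R_1R_2$, and the diagonals multiply.
\end{proof}

The procedure in a) is the same for all models, and it preserves the moduli. It is therefore enough to compare pivot vectors.

From now on fix $s_1\in(s_0,s_*)$ such that \eqref{VW} holds near $[0,s_1]$. We write
\[
n=\lfloor s_1N\rfloor,\qquad t=k/N,\qquad \sigma^2=-\dot\ell,\qquad I_k=\{x:|x-\ell(t)|\le N^{-1/2}\log N\}.
\]
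The pivots of the gas \eqref{gas} are independent, with densities $\pi_k(x)\propto e^{(N-k)x-NV(x)+W(x)}$. For $k\le n$, Laplace's method shows that the mass of $\pi_k$ outside $I_k$ decays faster than any power of $N$. Its mean is $\ell(t)+N^{-1}\big(W'/V''-V'''/2V''^2\big)+O(N^{-2})$, and $V''(\ell(t))=\sigma^{-2}(t)$. By \eqref{VW} we obtain
\begin{equation}\label{pi}
\E_\pi\xi_k=\ell(t)-\frac{\sigma^2(t)}{2N}+O(N^{-2}),\qquad
\Var_\pi\xi_k=\frac{\sigma^2(t)}N+O(N^{-2}),\qquad
\E_\pi e^{\xi_k}=e^{\ell(t)}+O(N^{-2}).
\end{equation}

\subsection{The chain of Schur complements}

Let $X$ be bi-invariant, and let $A_k$ be the Schur complement in $A=X^*X$ of its upper left $k\times k$ corner. Then $e^{\xi_k}=(A_k)_{11}$. Given the earlier pivots and the spectra of $A_0,\dots,A_k$, the law of $A_k$ is invariant under unitary conjugation. Let $a_1,\dots,a_{N-k}$ be its eigenvalues. The spectral weights $q_i$ of the first basis vector are then uniformly distributed on the simplex.

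The matrix $0\oplus A_{k+1}$ is obtained from $A_k$ by subtracting a positive matrix of rank one. Hence the spectra interlace, and
\[
e^{\xi_k}=\sum_iq_ia_i,\qquad \det(1+vA_{k+1})=\det(1+vA_k)\,e^{-\xi_k}\sum_i\frac{q_ia_i}{1+va_i}.
\]
We may thus generate the pivots from the spectrum of $A$ and a sequence of independent uniform points $q$. Let $\F_k$ be the $\sigma$-field generated by this spectrum and the points used in steps $0,\dots,k-1$. Define
\[
Y_k(v)=\log\det(1+vA_k)+\sum_{j<k}\xi_j,\qquad u_k(v)=\frac{Y_k'(v)}N=\frac1N\sum_i\frac{a_i}{1+va_i}.
\]
Then
\begin{equation}\label{step}
Y_{k+1}(v)=Y_k(v)+\log\frac{u_k(v)}{1-t}+\log(1+\eta_k(v)),\qquad
\eta_k(v)=\frac{1-t}{u_k(v)}\sum_i\frac{q_ia_i}{1+va_i}-1.
\end{equation}
The $\eta_k(v)$ are martingale differences.

\section{First- and second-order transforms}\label{s3}

Consider one regular factor. By the definition of the $S$-transform, $v(s)$ is the inverse of the function $v\mapsto\int\frac{va}{1+va}\,d\mu(a)$, which has positive derivative on $[0,\infty)$. So $v$ is analytic near $[0,s_1]$. We have
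\[
u(s):=\int\frac{a\,d\mu(a)}{1+v(s)a}=\frac s{v(s)},\qquad \ell(s)=\log\frac{u(s)}{1-s}.
\]
The number $e^{\ell(s)}$ is the mean of $a$ under the normalized weight $(1+v(s)a)^{-1}d\mu(a)$. Since $\mu$ is not a point mass, it follows that $\sigma^2=-\dot\ell>0$.

At $z=-1/v(s)$ we have $G_a(z)=y(s)$. The derivative of $\Psi_N(-1/z)$ in $z$ is $\Tr(z-A)^{-1}-NG_a(z)$. Therefore \eqref{cmss} turns the definition of $H$ into
\begin{equation}\label{H}
H(s,s')=\frac{\partial^2}{\partial s\,\partial s'}\left[\Cov\big(\Psi(v(s)),\Psi(v(s'))\big)+\log\frac{v(s)-v(s')}{s-s'}\right].
\end{equation}
This identity holds near the origin, and it provides the analytic continuation that is meant in \eqref{data}. Integrating it gives, for $s\le s'$,
\begin{equation}\label{cov}
\int_0^s\sigma^2+\int_0^s\!\!\int_0^{s'}H=\Cov\big(\Psi(v(s)),\Psi(v(s'))\big)+\log\frac{(1-s)\,u(s')\,(v(s')-v(s))}{s'-s}.
\end{equation}

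For a product, we will construct a Gaussian process $B$ on $[0,s_1]$ with
\begin{equation}\label{B}
\E B(s)=\int_0^sm,\qquad \Cov(B(s),B(s'))=\int_0^{\min(s,s')}\sigma^2+\int_0^s\!\!\int_0^{s'}H.
\end{equation}
The field of the Main Theorem is $\cL(f)=\int f'(\ell(s))\,dB(s)$. It generates the same $\sigma$-field as the restriction of $B$ to $[0,s_0]$.

\begin{rem}
Under $\Gamma_0$, the derivative $\mathsf w=\dot B/\sigma$ is a white noise on $[0,s_0]$. Let $\mathsf h=m/\sigma$, and let $\mathsf K$ be the trace class operator on $L^2[0,s_0]$ with kernel $H(s,s')/(\sigma(s)\sigma(s'))$. The usual formula for equivalent Gaussian measures reads
\begin{equation}\label{D}
D=\det(1+\mathsf K)^{-1/2}\exp\Big(\tfrac12\langle\mathsf w,\mathsf K(1+\mathsf K)^{-1}\mathsf w\rangle+\langle\mathsf w,(1+\mathsf K)^{-1}\mathsf h\rangle-\tfrac12\langle\mathsf h,(1+\mathsf K)^{-1}\mathsf h\rangle\Big).
\end{equation}
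Thus the second-order $R$-transform acts on the gas as an additional pair interaction between the moduli.
\end{rem}

\section{Preliminary Results for the Proof of the Main Theorem}\label{s4}

Conditioning on an event of probability $1-o(1)$ changes the laws by $o(1)$ in total variation. We may therefore assume, for each factor, that $\|A\|\le K$ and that $|\Psi_N|\le\log N$ on a fixed complex neighbourhood of $[0,v(s_1)]$.

We write $Z\prec N^{-\alpha}$, or $Z=\Op(N^{-\alpha})$, if $\PP(|Z|>N^{\varepsilon-\alpha})=O(N^{-p})$ for all $\varepsilon,p>0$, uniformly in the parameters. Two rules will be used throughout. By Burkholder's inequality, a sum of at most $N$ polynomially bounded martingale differences, each $\prec N^{-\alpha}$, is $\prec N^{1/2-\alpha}$. By Cauchy's formula, bounds on analytic functions hold uniformly, together with bounds on their derivatives, on slightly smaller domains.

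We first consider a single factor. Its spectral distribution tends to $\mu$, and $s_1<\mu((0,\infty))$. By interlacing, there is $c>0$ such that each $A_k$ with $k\le n$ has at least $cN$ eigenvalues greater than $c$. Hence, on a small complex neighbourhood $\mathcal U$ of $[0,v(s_1)]$, the functions $u_k$ are uniformly bounded and have real part bounded below. On $\mathcal U$ the functions $\eta_k$ are bounded, and $\E[|\eta_k|^p\mid\F_k]\le C_pN^{-p/2}$. Moreover $\Cov(q_i,q_j)=\big((N-k)\delta_{ij}-1\big)/\big((N-k)^2(N-k+1)\big)$, which gives
\begin{equation}\label{etacov}
N\,\E[\eta_k(v)\eta_k(v')\mid\F_k]=\frac{u_k(v)-u_k(v')}{(v'-v)\,u_k(v)\,u_k(v')}-\frac1{1-t}+O(N^{-1}).
\end{equation}

We follow \eqref{step} along the lines
\[
w_t(s)=\frac{s-t}{u(s)},
\]
which start at $v(s)$ and reach $0$ at time $t=s$. Let $\mathcal D_k$ be the set of complex $s$ within a small fixed distance of $[t,s_1]$. On this set $w_t$ takes values in $\mathcal U$. It is also injective there, since $\dot w_t=(1-(s-t)\dot u/u)/u>0$ on $[t,s_1]$. Define
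\[
Z_k(s)=\Psi_N(v(s))+\sum_{j<k}\eta_j(w_{j/N}(s)),\qquad M_k=\dot Z_k(t),\qquad
\gamma_t(s,s')=-\frac\partial{\partial t}\log\frac{w_t(s)-w_t(s')}{1-t}.
\]
Then $Z_k\prec1$, $M_k\prec1$ and $\gamma_t(t,t)=\sigma^2(t)$.

\begin{prop}\label{flow}
For $k\le n$ and $s,s'\in\mathcal D_k$, the following hold.

\smallskip\noindent\textbf{a)} $u_k(w_t(s))=u(s)+\Op(N^{-1})$.

\smallskip\noindent\textbf{b)} $N\,\E[\eta_k(w_t(s))\,\eta_k(w_t(s'))\mid\F_k]=\gamma_t(s,s')+\Op(N^{-1})$.

\smallskip\noindent\textbf{c)} $\sum_{j<k}\xi_j=N\int_0^t\ell+Z_k(t)+\Op(N^{-1/2})$.

\smallskip\noindent\textbf{d)} $\log\E[e^{\xi_k}\mid\F_k]=\ell(t)+M_k/N+\Op(N^{-3/2})$.
\end{prop}

\begin{proof}
Write $u=u(s)$ and $w=w_t(s)$. Unless another argument is shown, $u_k$, $\eta_k$ and their derivatives are evaluated at $w$. The next point on the line is $w-1/(Nu)$. Differentiating \eqref{step} and expanding gives
\[
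u_{k+1}\Big(w-\frac1{Nu}\Big)-u_k=\frac{u_k'}N\Big(\frac1{u_k}-\frac1u\Big)+\frac{\eta_k'}N+\Op(N^{-2}).
\]
The first term on the right is $O(|u_k-u|/N)$. The partial sums of the second are $\prec N^{-1}$, and so is the initial error $\Psi_N'(v(s))/N$. Gronwall's inequality proves a). Statement b) follows from a) and \eqref{etacov}, because $\partial_tw_t(s)=-1/u(s)$.

Expanding \eqref{step} itself and using a), we get
\[
Y_{k+1}\Big(w-\frac1{Nu}\Big)-Y_k(w)=-\frac{u_k}u+\log\frac{u_k}{1-t}-\frac{u_k'}{2Nu^2}+\eta_k-\frac{\eta_k^2}2+\Op(N^{-3/2}).
\]
By a), $-u_k/u+\log u_k=-1+\log u+\Op(N^{-2})$. By \eqref{etacov},
\[
\E[\eta_k^2\mid\F_k]=-\frac{u_k'}{Nu^2}-\frac1{N-k}+\Op(N^{-2}).
\]
Replacing $\eta_k^2$ by its conditional mean changes the partial sums by $\Op(N^{-1/2})$, and it cancels the term with $u_k'$. What remains of the increment is
\[
-1+\log u-\log\big(1-t-\tfrac1{2N}\big)+\eta_k+\Op(N^{-3/2}).
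\]
Summing, with the midpoint rule for the second logarithm, we find
\[
Y_k(w_t(s))=N\left(\int\log(1+v(s)a)\,d\mu(a)-t+t\log u(s)-\int_0^t\log(1-\tau)\,d\tau\right)+Z_k(s)+\Op(N^{-1/2}).
\]
At $s=t$, the left side is $Y_k(0)=\sum_{j<k}\xi_j$. The derivative in $s$ of the bracket, at $s=t$, is $u\dot v+v\dot u=1$. Its total derivative along $s=t$ is therefore $\ell(t)$, which proves c). Differentiating the whole identity in $s$ at $s=t$ gives
\[
Nu_k(0)/u(t)=N+M_k+\Op(N^{-1/2}).
\]
Since $\E[e^{\xi_k}\mid\F_k]=u_k(0)/(1-t)$, this is d).
\end{proof}

We now pass to the product. Run the $d$ chains independently, and let $\F_k$ be their joint past. From here on, $\xi_k$, $Z_k$, $M_k$ and $\gamma_t$ denote the sums over the factors. By Proposition \ref{kernel} c), $\xi$ has the law of the pivot vector of $X$. Statements c) and d) of Proposition \ref{flow} remain true. Again summing over the factors, put
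\[
e_k=\sum\eta_k(0),\qquad \zeta_k(s)=\sum\frac\partial{\partial s}\eta_k(w_t(s)).
\]
Let $c_t(s)=\partial_s\gamma_t(s,t)/\sigma^2(t)$. By \eqref{step} and Proposition \ref{flow} d),
\begin{equation}\label{xi}
\xi_k=\ell(t)+\frac{M_k}N+e_k-\frac12\sum\eta_k(0)^2+\Op(N^{-3/2}).
\end{equation}
In particular, $\xi_k=\ell(t)+e_k+\Op(N^{-1})$.

\begin{prop}\label{onestep}
Let $k<n$, and let $p_k$ be the conditional density of $\xi_k$ given $\F_k$.

\smallskip\noindent\textbf{a)} Uniformly for $x\in I_k$,
\[
\frac{p_k(x)}{\pi_k(x)}=1+\frac{M_k}{\sigma^2(t)}\,(x-\ell(t))+\Op(N^{-1}).
\]

\noindent\textbf{b)} For $t\le s\le s_1$, we have $\E[\zeta_k(s)\mid\F_k,\xi_k]=c_t(s)\,e_k+\Op(N^{-1})$.
\end{prop}

\begin{proof}
\emph{One factor.} Fix the past. By Proposition \ref{flow}, outside a negligible event the eigenvalues $a_i$ have mean $e^{\ell(t)}+o(1)$ and variance bounded below. Write $q_i=E_i/\sum_lE_l$ with independent standard exponential variables $E_i$. The denominator is independent of $q$, and its inverse has mean $1/(N-k-1)$. Hence the density of $T=\sum q_ia_i$ at $\varrho=e^x$ is $N-k-1$ times the density at $0$ of $\sum E_i(a_i-\varrho)$.

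For $x$ near $\ell(t)$ there is a small $\tau$, analytic in $x$, such that
\[
\sum_ib_i=0,\qquad\text{where}\quad b_i=\frac{a_i-\varrho}{1+\tau(a_i-\varrho)}.
\]
By exponential tilting, the density at $0$ of $\sum E_i(a_i-\varrho)$ is $e^{\Lambda(x)}$ times that of $\sum E_ib_i$, where $\Lambda(x)=-\sum\log(1+\tau(a_i-\varrho))$. The characteristic function of $\sum E_ib_i$ is $\prod(1-\mathrm i\theta b_i)^{-1}$, and its modulus is at most $(1+c\theta^2)^{-cN}$. In the Fourier inversion at $0$, the cubic term is odd and integrates to zero. So this density equals $(2\pi\sum b_i^2)^{-1/2}(1+O(N^{-1}))$.

Weighting the law by $E_i$ amounts to adding one more summand $E'b_i$, which changes this value by a factor $1+O(N^{-1})$. Therefore we also have
\begin{equation}\label{regr}
\E[q_i\mid T=\varrho]=\frac{1+O(N^{-1})}{(N-k)\big(1+\tau(a_i-\varrho)\big)}.
\end{equation}

Put $v=\tau/(1-\tau\varrho)$, so that $1+\tau(a_i-\varrho)=(1-\tau\varrho)(1+va_i)$. The equation for $\tau$ and the derivative of $\Lambda$ become
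\[
u_k(v)=\frac{(1-t)\varrho}{1+v\varrho},\qquad \Lambda'(x)=(N-k)\tau\varrho=Nv\,u_k(v).
\]
The root $v$ is simple, because the variance of the $a_i$ is bounded below. If $x=\ell(s)$, then at $v=w_t(s)$ the right side of the first equation equals $u(s)$. By Proposition \ref{flow} a), the root is $w_t(s)+\Op(N^{-1})$, and $\Lambda'(x)=N(s-t)+\Op(1)$. This holds in a complex neighbourhood of $\ell(t)$. Let $V$ be defined locally by $V'(\ell(s))=1-s$. Then, on a fixed neighbourhood of $\ell(t)$,
\begin{equation}\label{saddle}
p_k(x)=e^{(N-k)x-NV(x)+h_k(x)}\big(1+\Op(N^{-1})\big),
\end{equation}
where each derivative of $h_k$ of positive order is $\prec1$. The density of $T$ is log-concave and supported in $[0,K]$. So outside this neighbourhood, both $p_k$ and its total mass are exponentially small.

\emph{Several factors.} Apply Laplace's method to the convolution of the densities \eqref{saddle}. For $x=\ell(s)$, the phase has a non-degenerate maximum at the point $(\ell_1(s),\dots,\ell_d(s))$, and its maximal value has derivative $N(s-t)$ in $x$. Hence \eqref{saddle} holds for the sum, with the function $V$ of \eqref{VW}. The same computation shows that, given $\xi_k=\ell(s)$, the pivot of the $i$-th factor has mean $\ell_i(s)+\Op(N^{-1})$.

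\emph{Proof of a).} On $I_k$, the function $h_k-W$ is affine up to $\Op(N^{-1})$. After normalization,
\[
p_k/\pi_k=1+\beta_k(x-\ell(t))+\Op(N^{-1}),\qquad \beta_k\prec1 .
\]
Integrate $e^{x-\ell(t)}-1$ against $p_k$. By \eqref{pi} the result is $\beta_k\sigma^2(t)/N+\Op(N^{-3/2})$, and by Proposition \ref{flow} d) it is $M_k/N+\Op(N^{-3/2})$. This identifies $\beta_k$.

\emph{Proof of b).} Each factor contributes to $\zeta_k(s)$ an affine function of its weights $q_i$, with bounded coefficients. Its pivot is within $\Op(N^{-1/2})$ of $\ell_i(t)$. By \eqref{regr}, the mean of its contribution given its pivot is thus affine in this pivot, up to $\Op(N^{-1})$. The mean of this pivot given $\xi_k$ is in turn affine in $\xi_k$, up to $\Op(N^{-1})$. By \eqref{xi},
\[
\E[\zeta_k(s)\mid\F_k,\xi_k]=\alpha+\kappa e_k+\Op(N^{-1})
\]
for some $\F_k$-measurable $\alpha$ and $\kappa$. Taking the conditional mean gives $\alpha\prec N^{-1}$. Taking the conditional covariance with $\xi_k$, and using Proposition \ref{flow} b), gives $\kappa=c_t(s)+\Op(N^{-1/2})$.
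\end{proof}

\section{Proof of the Main Theorem}\label{s5}

Proposition \ref{onestep} a) says that, given the past, $\xi_k$ is a pivot of the gas shifted by $M_k/N$. However, $M_k$ also depends on noise that the pivots do not reveal. The proof is split into two lemmas. The first finds the limit of the likelihood ratio on the large probability space, and the second integrates out the hidden noise.

Let $\omega_k(s)=\zeta_k(s)-\E[\zeta_k(s)\mid\F_k,\xi_k]$. For $s\in[0,s_1)$, define the observed and the hidden process by
\[
B_N(s)=\sum_{k<Ns}\Big(\xi_k-\ell\big(\tfrac{k+1/2}N\big)\Big),\qquad
\Omega_N(s)=\sum_{i=1}^d\frac d{ds}\Psi_N^{(i)}(v_i(s))+\sum_{k<Ns}\omega_k(s).
\]
Call step $k$ \emph{good} if $\xi_k\in I_k$ and $\frac12\le p_k/\pi_k\le2$ throughout $I_k$. Put $\rho_k=\pi_k(\xi_k)/p_k(\xi_k)$ if step $k$ is good, and $\rho_k=0$ otherwise. Let $\rho^{(N)}=\prod_{k<n}\rho_k$. Note that $\E\rho^{(N)}\le1$.

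\begin{lem}\label{l1}
The triple $(B_N,\Omega_N,\rho^{(N)})$ converges in finite-dimensional distributions to a triple $(B,\Omega,\rho)$. The process $B$ is Gaussian and satisfies \eqref{B}. The variable $\rho$ is a strictly positive measurable function of $(B,\Omega)$, and $\E\rho=1$.
\end{lem}

\begin{proof}
The martingale differences $\eta_k(w_t(s))$, $e_k$ and $\omega_k(s)$ have fourth moments $O(N^{-2})$. By Propositions \ref{flow} b) and \ref{onestep} b), the sums of their conditional covariances have deterministic limits, and these limits vanish between $e_k$ and $\omega_k(s)$. We apply the martingale central limit theorem \cite[Corollary 3.1]{HH80}, conditionally on $\F_0$. The partial sums converge jointly to Gaussian processes, independent of the $\Psi^{(i)}$. In particular, $\sum_{k<Ns}e_k$ converges to a continuous Gaussian martingale $\widetilde B$ with bracket $\int_0^s\sigma^2$, and $\Omega_N$ converges to a Gaussian process $\Omega$ independent of $\widetilde B$.

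By Proposition \ref{flow} c), $B_N(s)=Z_k(t)+o(1)$ in probability, with $k=\lceil Ns\rceil$. For each factor and $s\le s'$,
\[
\int_0^s\gamma_t(s,s')\,dt=\log\frac{(1-s)\,u(s')\,(v(s')-v(s))}{s'-s}.
\]
Together with \eqref{cov}, this proves \eqref{B}.

By Proposition \ref{onestep} b), $M_k=\Omega_N(t)+\sum_{j<k}c_{j/N}(t)\,e_j+\Op(N^{-1/2})$. So $M_{\lfloor Ns\rfloor}$ converges, jointly with the other processes, to
\[
M(s)=\Omega(s)+\int_0^sc_t(s)\,d\widetilde B(t).
\]
From the definition of $M_k$, we have $\E[(M_k-M_l)^2\mid\F_0]\le\Xi_N|k-l|/N$ with $\Xi_N$ tight. In the sums $N^{-1}\sum M_k$, $N^{-1}\sum M_k^2/\sigma^2$ and $\sum M_ke_k/\sigma^2$, we may therefore replace $M_k$ by its values on a fixed fine mesh. These sums converge to the corresponding integrals. Summing \eqref{xi} now gives
\[
B(s)=\widetilde B(s)+\int_0^sM.
\]

By Proposition \ref{onestep} a), $\rho_k-1+M_ke_k/\sigma^2(t)\prec N^{-1}$. The conditional mean of $\rho_k$ is $\pi_k(I_k)$ outside a negligible event, so these errors are martingale differences up to negligible terms. Expanding the logarithm, we get
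\[
\log\rho^{(N)}=-\sum_{k<n}\frac{M_ke_k}{\sigma^2(t)}-\frac1{2N}\sum_{k<n}\frac{M_k^2}{\sigma^2(t)}+\Op(N^{-1/2}).
\]
Hence
\[
\rho=\exp\Big(-\int_0^{s_1}\frac M{\sigma^2}\,d\widetilde B-\frac12\int_0^{s_1}\frac{M^2}{\sigma^2}\,ds\Big).
\]
The process $M$ is adapted and Gaussian, with bounded mean and variance. So $\sup_s\E e^{\delta M(s)^2}<\infty$ for some $\delta>0$. By Jensen's inequality, Novikov's condition holds on short intervals, and this implies $\E\rho=1$ \cite[Corollary 3.5.14]{KS91}.

Finally, $M$ is the unique solution of the linear Volterra equation
\[
M(s)+\int_0^sc_t(s)M(t)\,dt=\Omega(s)+\int_0^sc_t(s)\,dB(t).
\]
Thus $M$, $\widetilde B$ and $\rho$ are functions of $(B,\Omega)$.
\end{proof}

Let $\pi=\bigotimes_{k<n}\pi_k$. By \eqref{pi}, under $\pi$ the process $B_N$ converges to the Gaussian process \eqref{B} with $m=H=0$. We write $\E_0$ for expectations involving this limit.

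\begin{lem}\label{l2}
The law \eqref{B} has a strictly positive density $D_1$ with respect to the law with $m=H=0$. Let $G_N$ be any measurable functions of $(\xi_0,\dots,\xi_{n-1})$ with values in $[-1,1]$. If $(G_N,B_N)$ converges under $\pi$ to $(G,B)$, then
\[
\lim_{N\to\infty}\E\,G_N=\E_0[G\,D_1(B)].
\]
\end{lem}

\begin{proof}
Define a second law $\QQ_N$ for the chain. The initial spectra keep their law. At step $k$, draw $\xi_k$ from $\pi_k$, independently of the past. If the step is good, draw the weights $q$ from their original conditional law given $\F_k$ and $\xi_k$. Otherwise kill the chain, set all further $\omega_j$ equal to $0$, and continue to draw only the $\xi_j$.

Under $\QQ_N$ the pivots have law $\pi$ and are independent of $\F_0$. On the event of survival, $\QQ_N=\rho^{(N)}\PP$. By Lemma \ref{l1}, $\rho^{(N)}$ converges in law to a variable of mean $1$, while $\E\rho^{(N)}\le1$. So $\rho^{(N)}$ is uniformly integrable, and the probability of survival tends to $1$. Consequently, limits in probability under $\PP$ also hold under $\QQ_N$.

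Pass to a subsequence along which $(G_N,B_N,\Omega_N,\rho^{(N)})$ converges under $\PP$, with the processes taken at rational times. Call the limit law $\PP_\infty$. By uniform integrability, the same variables converge under $\QQ_N$, to the law $\QQ_\infty=\rho\,\PP_\infty$.

We claim that under $\QQ_\infty$ the process $\Omega$ is independent of $(G,B)$. Under $\QQ_N$, the later pivots are independent of $\F_{k+1}$. So the $\omega_k(s)$ are martingale differences for the enlarged filtration $\F_k\vee\sigma(\xi_0,\dots,\xi_{n-1})$, and until the chain is killed their conditional moments are the original ones given $(\F_k,\xi_k)$. Under $\PP$, the sum
\[
\sum_k\Big(\E[\omega_k(s)\omega_k(s')\mid\F_k,\xi_k]-\E[\omega_k(s)\omega_k(s')\mid\F_k]\Big)
\]
is a martingale of variance $O(N^{-1})$, and $\sum_k\E[\omega_k(s)^4\mid\F_k,\xi_k]$ has mean $O(N^{-1})$. Hence the hypotheses of the martingale central limit theorem hold under $\QQ_N$ for the enlarged filtration, with a deterministic limiting covariance. They still hold if $\QQ_N$ is reweighted by a uniformly bounded density depending on $\F_0$ and on the pivots. The limit of the sums of the $\omega_k(s)$ is therefore independent of $G$, $B$ and the $\Psi^{(i)}$. Since $\F_0$ is independent of the pivots, the claim follows.

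Now $\rho^{-1}$ is a function of $(B,\Omega)$. Put $D_1(B)=\E_{\QQ_\infty}[\rho^{-1}\mid B]$, which is positive. By the claim,
\[
\lim\E\,G_N=\E_{\QQ_\infty}[G\rho^{-1}]=\E_{\QQ_\infty}[G\,D_1(B)].
\]
The same identity for functions of $B$ shows that $D_1$ is the stated density. In particular, it does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{l2}, $\Gamma$ and $\Gamma_0$ are equivalent, and $D$ is the conditional expectation of $D_1$ given $B|_{[0,s_0]}$.

Let $G_N$ be any functions, with values in $[-1,1]$, of the set of points in $\{|z|>r\}$. By Proposition \ref{kernel} a), their expectations in both models are those of one and the same function of the labelled pivots above $\log r^2$. We call this function $G_N$ as well. The statistics $L_N(f)$ are functions of these pivots too.

Fix $s\in(s_0,s_1)$. In both models, the pivot of index $\lfloor Ns\rfloor$ equals $\ell(s)+\Op(N^{-1/2})$. By Proposition \ref{kernel} b) and a union bound, all later pivots lie below $\log r^2$ with probability $1-o(1)$. So $G_N$ may be regarded as a function of the pivots of index at most $Ns$.

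Pass to a subsequence along which $(G_N,B_N)$ converges under $\pi$. The pivots are independent under $\pi$, and $s$ may be taken arbitrarily close to $s_0$. Hence $(G,B|_{[0,s_0]})$ is independent of the increments of $B$ after $s_0$, and Lemma \ref{l2} gives
\begin{equation}\label{final}
\lim\int G_N\,dP_N=\E_0[G\,D].
\end{equation}

Next, expand $f(\xi_k)$ to second order around $\ell((k+\frac12)/N)$. Under $\pi$, the constant terms cancel the centering of $L_N(f)$ up to $o(1)$, by the midpoint rule. The linear terms converge to $\int f'(\ell)\,dB=\cL(f)$. The quadratic terms converge to $\frac12\int f''(\ell)\sigma^2ds=\frac12\int f''dx=0$, and the remainder is $\Op(N^{-1/2})$. Therefore
\[
\lim\left(\int G_N\,dP_N-\int G_N\,\Phi(L_N)\,dC_N\right)=\E_0\big[G\,(D-\Phi(\cL))\big]\le\E_0|D-\Phi(\cL)|.
\]
The $G_N$ were arbitrary, so this is the required upper bound for the norm. For the lower bound, take for $G_N$ a continuous function of finitely many $L_N(f)$, chosen so that $G$ approximates the sign of $D-\Phi(\cL)$.

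Contiguity in both directions follows from \eqref{final}, applied to indicator functions, since $D>0$.
\end{proof}

\begin{rem}
The proof uses $\mu$ only through the analytic functions $v$, $u$, $\ell$ near $[0,s_1]$, and through the lower bound on the number of eigenvalues above $c$. It is therefore unchanged if $\mu$ is replaced, in $\Psi_N$, in \eqref{VW} and in $L_N$, by deterministic measures $\mu_N\to\mu$ supported in $[0,K]$. One then takes smoothly convergent $V_N$ and $W_N$, with $W_N$ uniformly bounded. With $\mu_N$ the empirical measure of $A$ and $\Psi=0$, this covers bounded deterministic singular values with any non-degenerate limit, whatever the rate of convergence.
\end{rem}

\section{Applications}\label{s6}

\subsection{Comparison of eigenvalue laws.}

\begin{cor}\label{invariant}
Let $X$ and $\widetilde X$ be two products as in the Main Theorem, with the same function $\ell$. Then $P_N$ and $\widetilde P_N$ are mutually contiguous, and
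\[
\lim_{N\to\infty}\|P_N-\widetilde P_N\|=\|\Gamma-\widetilde\Gamma\|.
\]
For two regular matrices with the same limit $\mu$, this limit is zero if and only if they have the same infinitesimal distribution and the same second-order $R$-transform.
\end{cor}

\begin{proof}
Both laws are compared with the same $C_N$. Approximate $D$ and $\widetilde D$ in $L^1(\Gamma_0)$ by $\Phi(\cL)$ and $\widetilde\Phi(\cL)$, and note that $\int|\Phi-\widetilde\Phi|\,dC_N\to\E_{\Gamma_0}|\Phi-\widetilde\Phi|$. This gives the limit.

We have $\Gamma=\widetilde\Gamma$ exactly when $m=\widetilde m$ and $H=\widetilde H$ on $[0,s_0]$. By \eqref{data}, analyticity and $\Psi(0)=0$, this means that the means of $\Psi$ and $\widetilde\Psi$ agree and that the second-order $R$-transforms agree.
\end{proof}

\begin{cor}\label{transfer}
Let $\mathcal E_N$ be events depending on the points in $\{|z|>r\}$. Suppose there is a number $\alpha$ such that, for every $f\in\cT$, the probability of $\mathcal E_N$ for the gas \eqref{gas} with $W$ replaced by $W+f$ tends to $\alpha$. Then $P_N(\mathcal E_N)\to\alpha$.
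\end{cor}

\begin{proof}
Replacing $W$ by $W+f$ reweights $C_N$ by $e^{L_N(f)}$. These weights are bounded in $L^2(C_N)$. Indeed, the pivots of the gas are independent, and each contributes a factor $1+O(N^{-1})$.

Take $G_N=\mathbf 1_{\mathcal E_N}$ in \eqref{final}. Along any convergent subsequence, $\E_0[(G-\alpha)e^{\cL(f)}]=0$ for all $f\in\cT$. These exponentials span a dense subspace of $L^1(\Gamma_0)$, so $\E_0[GD]=\alpha$.
\end{proof}

\subsection{The second-order $R$-transform of a product.}

For second-order free $a$ and $b$, the main theorem of \cite{ALS26} states that
\begin{align*}
R_{ab}(x,x')={}&-\frac{\partial^2}{\partial x\,\partial x'}\log\left(1-xx'\,\frac{R_a(y_a)-R_a(y_a')}{y_a-y_a'}\,\frac{R_b(y_b)-R_b(y_b')}{y_b-y_b'}\right)\\
&+\frac{dy_a}{dx}\frac{dy_a'}{dx'}R_a(y_a,y_a')+\frac{dy_b}{dx}\frac{dy_b'}{dx'}R_b(y_b,y_b').
\end{align*}
Here $y_a$ and $y_b$ are the series in $x$ with $y_aR_a(y_a)=y_bR_b(y_b)=xR_{ab}(x)$, and a prime denotes evaluation at $x'$.

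\begin{prop}\label{additive}
If $a$ and $b$ have nonzero means, this formula is equivalent to $H_{ab}=H_a+H_b$.
\end{prop}

\begin{proof}
Put $xR_{ab}(x)=-s$. Then $y_a=-sS_a(-s)$, $y_b=-sS_b(-s)$ and $x=-sS_{ab}(-s)=-y_ay_b/s$. Substituting $R_a(y_a)=-s/y_a$ and $R_b(y_b)=-s/y_b$, the argument of the logarithm simplifies to
\[
-\frac{(s-s')(x-x')}{(y_a-y_a')(y_b-y_b')}.
\]
Multiply the formula by $\frac{dx}{ds}\frac{dx'}{ds'}$ and compare with \eqref{data}.
\end{proof}

Thus the transform computed in \cite{ALS26}, with $a$ and $b$ the limits of $X_1^*X_1$ and $X_2^*X_2$, is the one that enters the likelihood ratio \eqref{D} for the eigenvalues of $X_1X_2$.

\subsection{A second-order free Poisson element.}

Let $Y$ have entries $N^{-1/2}y_{ij}$, where the $y_{ij}$ are independent copies of a fixed complex variable $y$. Let $U$ be an independent Haar unitary matrix.

\begin{cor}\label{four}
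Suppose that $\E y=\E y^2=0$, $\E|y|^2=1$ and $\E|y|^4=2$. For every $r\in(0,1)$, the total variation distance between the sets of eigenvalues in $\{|z|>r\}$ of $UY$ and of a normalized Ginibre matrix tends to $0$.
\end{cor}

\begin{proof}
If $U'$ is another independent Haar unitary, then $UY$ has the same eigenvalue law as the bi-invariant matrix $UYU'$. Under the stated conditions $\|Y\|\to2$. Moreover, Bai and Silverstein \cite[Theorem 1.1 and Lemma 1.1]{BS04} proved that $\Tr(z-Y^*Y)^{-1}$, centered by the Marchenko--Pastur law, converges on contours around $[0,4]$ to a centered Gaussian process whose law does not depend on that of $y$. By Cauchy's formula, $UYU'$ is regular, with the same $\mu$ and $\Psi$ as the Ginibre matrix. Now apply Corollary \ref{invariant}.
\end{proof}

Every limit theorem for the Ginibre eigenvalues in such a region thus holds for $UY$. This includes statistics that involve all the points at once, such as extreme gaps.

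\subsection{A semicircular element.}

Let $S$ be a normalized GUE matrix, and let $X=USU'$. It is regular with $m=0$, by the central limit theorem for analytic statistics of Wigner matrices \cite{BY05}. Its first-order data are those of the Ginibre matrix:
\[
\ell(s)=\log(1-s),\qquad y(s)=-\frac s{1-s},\qquad v(s)=\frac s{(1-s)^2}.
\]
The square of a semicircular element has second-order $R$-transform $(1-z-w)^{-2}$ \cite{MST09}, so \eqref{data} gives
\[
H(s,s')=\frac1{(1-ss')^2}.
\]
If instead the squared singular values are deterministic and sit at the quantiles $(i-\frac12)/N$ of the Marchenko--Pastur law, then $\Psi=0$, and \eqref{H} gives $H(s,s')=-(1-ss')^{-2}$.

In both cases the eigenvalues in $\{|z|>r\}$ are contiguous to those of the Ginibre matrix, and $\|P_N-C_N\|$ converges to a number strictly between $0$ and $2$. So these eigenvalues detect the second-order difference between semicircular and circular elements that is discussed in \cite{ALS26}, but no test based on them detects it with probability tending to one.

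\appendix
\section{An Application to the Characteristic Polynomial}

The characteristic polynomial depends on all the eigenvalues. The following inequality, valid for every $N$, controls those which the Main Theorem leaves out.

\begin{lem}\label{energy}
Consider the eigenvalues of any bi-invariant matrix, or a configuration of the form \eqref{form}. Let $p\ge1$ be an integer, and let $g$ be a smooth real function on $\R$ with $g,g'\in L^2$. Then, with the convention $g(-\infty)=0$,
\[
\E\Big|\sum_ig(\log|z_i|^2)\,e^{\mathrm ip\arg z_i}\Big|^2\le\int_\R\Big(g'(x)^2+\frac{p^2}4g(x)^2\Big)dx.
\]
\end{lem}

\begin{proof}
By the approximation in Proposition \ref{kernel}, it suffices to treat \eqref{form}. Expand $|\Delta|^2$ and integrate over the arguments. Only the identity and the transpositions of two exponents at distance $p$ contribute. The left side therefore equals
\[
\sum_k\E\,g(\xi_k)^2-\sum_{k<N-p}\E\big[g(\xi_k)g(\xi_{k+p})\,e^{-p(\xi_k-\xi_{k+p})/2}\big].
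\]
Let $I(x)=\int_{-\infty}^x(g'^2+p^2g^2/4)$, and put $\delta=p(x-x')/2$. Minimizing this energy between prescribed values at $x$ and $x'$ gives
\[
\tfrac12\big(g(x)^2+g(x')^2\big)\cosh\delta-g(x)g(x')\le\tfrac1p\big(I(x)-I(x')\big)\sinh\delta .
\]
The law of $(\xi_k,\xi_{k+p})$ is $e^{\delta}$ times a symmetric measure. Integrating against that measure, we get
\[
\E\Big[\tfrac12g(\xi_k)^2+\tfrac12g(\xi_{k+p})^2-g(\xi_k)g(\xi_{k+p})e^{-p(\xi_k-\xi_{k+p})/2}\Big]\le\tfrac1p\,\E\big[I(\xi_k)-I(\xi_{k+p})\big].
\]
Also $\frac12g(x)^2\le\frac1p\min\big(I(x),I(\infty)-I(x)\big)$. Along each residue class of indices modulo $p$, these bounds telescope to $I(\infty)/p$. There are at most $p$ classes.
\end{proof}

\begin{prop}
Let $X$ be as in the Main Theorem. Let $\mathcal K\subset\{|w|>r\}$ be compact, let $b_N$ be deterministic continuous real functions on $\mathcal K$, and put
\[
\mathfrak m_N=\sup_{w\in\mathcal K}\Big(\sum_{i=1}^N\log|w-z_i|-b_N(w)\Big).
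\]
The sequence $\mathfrak m_N$ is tight for the eigenvalues of $X$ if and only if it is tight for the gas \eqref{gas}. If $c_N\to\infty$, then $\mathfrak m_N/c_N\to0$ in probability in one model if and only if it does so in the other.
\end{prop}

\begin{proof}
Choose $r'$ with $r<r'<\min_{\mathcal K}|w|$, and a smooth radial function $\chi$ equal to $1$ on $\{|z|\le r\}$ and to $0$ on $\{|z|\ge r'\}$. Then
\[
\sum_i\log|w-z_i|=N\log|w|+\sum_i(1-\chi(z_i))\log\Big|1-\frac{z_i}w\Big|-\operatorname{Re}\sum_{p\ge1}\frac1{p\,w^p}\sum_i\chi(z_i)z_i^p.
\]
By Lemma \ref{energy}, $\E|\sum_i\chi(z_i)z_i^p|^2\le Cp\,r'^{\,2p}$ in both models. So the supremum over $\mathcal K$ of the modulus of the last term has bounded expectation. The other terms depend only on the points in $\{|z|>r\}$. Tightness and convergence to zero in probability are preserved by contiguity.
\end{proof}

The maximum of $\log|\det(w-X)|$ on $\mathcal K$ is thus reduced, up to terms of order one, to the same question for the Coulomb gas. For the Ginibre ensemble, the leading order $(\log N)/\sqrt2$ of the centered maximum was found by Lambert \cite{L20}.

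\end{document}
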